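# The second coefficient of the stability thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a big line bundle on a projective klt pair. Jin, Rubinstein and Tian proved $\delta_k=\delta+O(1/k)$ when $\delta$ is computed by a divisor, and Peng removed that hypothesis. We prove that $k(\delta_k-\delta)$ always converges, and we compute the limit. For every klt Fano variety,
$$\delta_k=\delta+\frac{\delta(\delta-1)}{2k}+o(1/k).$$
A third coefficient need not exist, even for an ample line bundle on a smooth curve. We also prove a two-term asymptotic Riemann–Roch formula for arbitrary big line bundles.

## 1. Introduction

Let $(X,\Delta)$ be a complex projective klt pair of dimension $n\ge1$, with $\Delta$ an effective $\mathbb Q$-divisor. Let $L$ be a big line bundle and $d_k=h^0(X,kL)$. A *$k$-basis type divisor* is $\frac1{kd_k}\sum\operatorname{div}(s_i)$, where $(s_i)$ is a basis of $H^0(X,kL)$. The Fujita–Odaka invariant $\delta_k$ is the least log canonical threshold of such a divisor.

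Throughout, $v=\operatorname{ord}_F$, where $F$ is a prime divisor on a smooth projective model over $X$. We omit pullbacks from the notation. Let $S_k(v)$ be the maximum of $v(D)$ over $k$-basis type divisors $D$, and put
$$S(v)=S(L;v)=\frac1{\operatorname{vol}L}\int_0^\infty\operatorname{vol}(L-tF)\,dt .$$
By Blum–Jonsson [BJ20] (see [Pe, §2.3] for pairs),
$$\delta_k=\inf_v\frac{A_{X,\Delta}(v)}{S_k(v)},\qquad \delta=\delta(L):=\lim_k\delta_k=\inf_v\frac{A_{X,\Delta}(v)}{S(v)} .$$
The last formula also defines $\delta$ for big $\mathbb Q$-line bundles.

### Previous results

- Jin–Rubinstein [JR, Problem 1.2] asked whether $\delta_k$ has an asymptotic expansion in $1/k$, and what its coefficients are. They solved the problem for polarized toric varieties. For toric Fano varieties they found the second coefficient $\delta(\delta-1)/2$ [JR, §2.4].
- Jin–Rubinstein–Tian [JRT, Theorem 1.2] proved $\delta_k=\delta+O(1/k)$ for big $L$, assuming that $\delta$ is computed by a divisorial valuation.
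- Peng [Pe, Theorem 1.1] proved $\delta_k=\delta+O(1/k)$ unconditionally, as well as the same bound for the $\alpha$-invariant. To my knowledge this is the best general result.

### New results

Fix a log resolution $\pi:Y\to X$ of $(X,\Delta)$. For a divisor $D$ on $Y$ put $\nabla_DS(v)=\frac d{dt}\big|_{t=0}S(L+tD;v)$, and set
$$\beta(v)=A_Y(v)+\nabla_{K_Y}S(v).$$
When $X$ is klt, $\beta=A_X+\nabla_{K_X}S$ (see §6). For ample $L$ this is the $\beta$-invariant of Dervan–Legendre [DL], in the form used in [BJ23]. Define
$$\beta_*=\lim_{\varepsilon\downarrow0}\ \inf\Big\{\frac{\beta(v)}{A_{X,\Delta}(v)}\ :\ \frac{S(v)}{A_{X,\Delta}(v)}\ge\frac1\delta-\varepsilon\Big\}.$$

**Theorem A.** *For every projective klt pair and every big line bundle, $\beta_*$ is finite and*
$$\delta_k=\delta+\frac{\delta^2\beta_*}{2k}+o\Big(\frac1k\Big).$$
*The inequality "$\le$" holds with error $O(k^{-2})$.*

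**Theorem B.** *Suppose $\Delta=0$.*

1. *We have*
$$\frac k{\delta_k(L)}=\frac1{\delta\big(kL-\frac12K_X\big)}-\frac12+o(1).$$
*The error is $O(1/k)$ if $L$ and $-K_X-\frac n{n+1}\delta(L)L$ are ample.*
2. *If $X$ is a klt Fano variety polarized by $-K_X$, then, for $k$ divisible by the Cartier index,*
$$\delta_k=\delta+\frac{\delta(\delta-1)}{2k}+o\Big(\frac1k\Big).$$
*The error is $O(k^{-2})$ if $\delta<\frac{n+1}n$.*

In §7 we give an ample line bundle on a genus two curve for which $\delta_k$ has no $k^{-2}$ coefficient. So the expansion asked for in [JR] always exists to two terms, and in general no further. I do not know whether the errors $o(1/k)$ above are always $O(k^{-2})$.

The proofs rest on the next theorem. Following [JRT], let $kS_{k,m}(v)$ be the average of the $m$ largest jumping numbers of $v$ on $H^0(kL)$. For $0<\tau\le1$ let
$$\mathcal S_\tau(v)=\frac1\tau\int_0^\infty\min\Big\{\tau,\frac{\operatorname{vol}(L-tF)}{\operatorname{vol}L}\Big\}dt .$$
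The Grassmannian thresholds of [JRT] are $\delta_{k,m}=\inf A_{X,\Delta}/S_{k,m}$ and $\boldsymbol\delta_\tau=\inf A_{X,\Delta}/\mathcal S_\tau$.

**Theorem C.** *There are constants $C,k_0$, independent of $v$ and $m$, such that the following hold for $k\ge k_0$.*

1. *For all $v$ and all $1\le m\le d_k$,*
$$|S_{k,m}(v)-\mathcal S_{m/d_k}(v)|\le\frac CkA_{X,\Delta}(v),\qquad|\delta_{k,m}-\boldsymbol\delta_{m/d_k}|\le\frac Ck .$$
2. *For each $v$, $\ S_k(v)=S(v)-\frac{\beta(v)}{2k}+O_v(k^{-2})$. The error is at least $-CA_{X,\Delta}(v)/k^2$.*
3. *With $\langle\cdot\rangle$ the positive intersection product on $Y$,*
$$h^0(kL)=\frac{\operatorname{vol}L}{n!}k^n-\frac{\langle L^{n-1}\rangle\cdot K_Y}{2(n-1)!}k^{n-1}+O(k^{n-2}).$$

For $m=d_k$, part 1 is the uniform bound on $|S_k-S|$ left open in the introduction of [Pe]. Part 2 extends the Donaldson–Futaki computation for dreamy divisors [DL] to all divisors, with no finite generation hypothesis. Part 3 is standard for nef and big $L$. For general big $L$, its second coefficient was studied by Li [Li, §4], who doubted that such an expansion holds.

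### Method

In characteristic $p$ we have $H^0(qM)=H^0(M\otimes\mathrm{Fr}_*\mathcal O_Y)$, where $\mathrm{Fr}$ is the $q$-power Frobenius. This compares a finite level directly with the limit. The term $K_Y/2$ comes from the determinant of $\mathrm{Fr}_*\mathcal O_Y$, and $A_Y(v)/2$ comes from comparing two norms on its generic fibre.

This use of Frobenius is modelled on the second coefficient of Hilbert–Kunz functions [HMM]. Frobenius is also used to bound volumes by finite-level data in [FD]. To control the valuations computing $\delta_k$, we use Demailly's approximation by multiplier ideals.

## 2. Notation and linear algebra

The definitions in this section make sense on a smooth projective variety $Y$ over any algebraically closed field $\kappa$. Let $\mathbb K$ be the function field, and write $A=A_Y(v)\ge1$.

For a divisor $M$, regard $H^0(M)$ as a subspace of $\mathbb K$, and put
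$$\mathcal F^\lambda H^0(M)=\{f\in H^0(M):v(f)+v(M)\ge\lambda\}.$$
Let $Z$ be either $Y$ or a prime divisor on $Y$. Let $N_Z(M,\lambda)$ be the dimension of the restriction of $\mathcal F^\lambda H^0(M)$ to $Z$, and set
$$h_Z(M)=N_Z(M,0),\qquad W_Z(M)=\int_0^\infty N_Z(M,\lambda)\,d\lambda .$$
These depend only on the linear equivalence class of $M$. We drop the subscript when $Z=Y$. Thus $S_k(v)=W(kL)/(k\,h(kL))$. For a prime divisor $Z$, the restriction sequence gives
$$N(M,\lambda)=N(M-Z,\lambda-v(Z))+N_Z(M,\lambda).\tag{2.1}$$

A *coordinate system* is a tuple $x=(x_1,\dots,x_n)\in\mathbb K^n$ with $dx:=dx_1\wedge\dots\wedge dx_n\ne0$. With all divisors taken on $Y$, put
$$\Pi_x=\sum_i(x_i)_\infty,\qquad G_x=\Pi_x+(\operatorname{div}dx)_+,\qquad A_x(v)=v(x_1\cdots x_n)-v(\operatorname{div}dx).$$
The system $x$ is regular and étale exactly off $\operatorname{Supp}G_x$.

A coordinate system $t$ is *adapted to $F$* if it is regular and étale at the generic point of $F$, and $t_1$ is a local equation of $F$. In that case $A_t(v)=A$.

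### Weights

A *norm* on a finite-dimensional $\kappa$-vector space $U$ is the order function $\nu:U\to\mathbb R\cup\{\infty\}$ of a finite, separated, exhaustive decreasing filtration. Its *weight* $\operatorname{wt}(U,\nu)$ is the sum of the jumping numbers. Equivalently, it is the maximum of $\sum\nu(u_i)$ over bases $(u_i)$.

The weight is increasing in $\nu$. It is additive over a subspace and the corresponding quotient, with their induced filtrations. If $\nu\ge0$, then $\operatorname{wt}(U,\nu)=\int_0^\infty\dim\{\nu\ge\lambda\}\,d\lambda$. Hence, if $\nu\ge0$ and $U_1,U_2\subset U$ are subspaces,
$$\operatorname{wt}(U_1\cap U_2)\ge\operatorname{wt}(U_1)+\operatorname{wt}(U_2)-\operatorname{wt}(U).\tag{2.2}$$

**Lemma 2.1.** *Let $(b_i)$ and $(e_j)$ be bases of an $r$-dimensional $\mathbb K$-vector space. Suppose $\nu(\sum g_ib_i)=\min_i(v(g_i)+\nu(b_i))$. Let $B\subset\mathbb K$ be a finite-dimensional $\kappa$-subspace, and let $U=\bigoplus_jBe_j$. Then*
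$$\dim B\sum_j\nu(e_j)\ \le\ \operatorname{wt}(U,\nu)-r\operatorname{wt}(B,v)\ \le\ \dim B\Big(v(\det(e/b))+\sum_i\nu(b_i)\Big).$$

*Proof.* For the first inequality, use the basis $(u_ie_j)$, where $(u_i)$ realizes $\operatorname{wt}(B,v)$.

For the second, let $\gamma_j$ be the supremum of $\nu$ on $e_j+\sum_{i<j}\mathbb Ke_i$. For any elements $e'_j$ of these cosets, expanding the determinant gives
$$v(\det(e/b))=v(\det(e'/b))\ge\sum\nu(e_j')-\sum\nu(b_i).$$
So $\sum\gamma_j\le v(\det(e/b))+\sum\nu(b_i)$. Filter $U$ by its partial sums. On the $j$-th quotient, the class of $ue_j$ has norm at most $v(u)+\gamma_j$. Now add the weights of the quotients. ∎

## 3. Frobenius estimates

In this section $\kappa$ has characteristic $p>0$, and $F$ lies on a smooth projective model over $Y$. Let $q$ be a power of $p$, and put
$$r=q^n,\qquad\theta=\tfrac12(1-1/q).$$

Let $\mathbb K_q$ be $\mathbb K$, viewed as a $\mathbb K$-vector space through $g\cdot f=g^qf$. Since $\kappa$ is perfect, this twist does not change dimensions over $\kappa$. For any coordinate system $x$, the monomials $x^a$ with $a\in\{0,\dots,q-1\}^n$ form a basis of $\mathbb K_q$. We write $f=\sum_af_a^qx^a$.

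Put $\mathbf q=(q-1,\dots,q-1)$. The iterated Cartier operator on rational top forms is $\mathcal C(f\,dx)=f_{\mathbf q}\,dx$. It is independent of $x$ [BK, §1.3]. Note that $f_a\,dx=\mathcal C(fx^{\mathbf q-a}dx)$.

**Lemma 3.1.**

1. *If $t$ is adapted to $F$, then $v(\sum g_a^qt^a)=\min_a(q\,v(g_a)+a_1)$.*
2. *For any $x$ and any $f\ne0$, we have $v(f_a)>v(f)/q-A-v(G_x)$.*
3. *For coordinate systems $x$ and $z$, the determinant $\det(z/x)$ of $(z^a)$ in the basis $(x^a)$ of $\mathbb K_q$ satisfies $\det(z/x)^2=\pm(dz/dx)^{2r\theta}$.*

*Proof.* (1) Terms with different $a_1$ have different values modulo $q$. Terms with the same $a_1$ have no cancellation in their leading parts, because the monomials in $t_2,\dots,t_n$ restrict to a basis of $\kappa(F)$ over $\kappa(F)^q$.

(2) For a top form $\eta$ put $\ell(\eta)=1+\operatorname{ord}_F\eta=A+v(\operatorname{div}_Y\eta)$. Computing $\mathcal C$ in the system $t$ and using (1), we get $q\,\ell(\mathcal C\eta)\ge\ell(\eta)$. For $\eta=fx^{\mathbf q-a}dx$ this gives
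$$q\,v(f_a)\ge v(f)-(q-1)\big(A+v(\operatorname{div}dx)+v(\Pi_x)\big)\ge v(f)-(q-1)(A+v(G_x)).$$
The claim follows because $A+v(G_x)>0$.

(3) The form $\langle f,g\rangle_x=\mathcal C(fg\,dx)/dx$ is $\mathbb K$-bilinear on $\mathbb K_q$. Its Gram matrix in the basis $(x^a)$ is a permutation matrix. The same holds for $z$.

With $J=dz/dx$ we have $\langle f,g\rangle_z=J^{-1}\langle Jf,g\rangle_x$. The $q$-th power of the linear map $f\mapsto Jf$ is the scalar $J$, so this map has determinant $J^{r/q}$. Taking Gram determinants gives $\pm1=J^{-r+r/q}\det(z/x)^2$. ∎

A *lattice* is a reflexive coherent subsheaf of rank $r$ of the constant sheaf $\mathbb K_q$. It is determined by its stalks at prime divisors. We use the lattices
$$\mathcal E=\mathrm{Fr}_*\mathcal O_Y,\qquad\Lambda_x(D)=\bigoplus_a\mathcal O_Y(D)\cdot x^a .$$
We have $H^0(M\otimes\mathcal E)=H^0(qM)$, and
$$\Lambda_x(-G_x)\subset\Lambda_x(-\Pi_x)\subset\mathcal E\subset\Lambda_x(G_x).\tag{3.1}$$
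The last inclusion is Lemma 3.1(2) applied to the prime divisors on $Y$, for which $A=1$.

**Proposition 3.2.** *Let $Z=Y$ and $x$ be arbitrary, or let $Z$ be a prime divisor and $x$ be adapted to $Z$. Put $e=\dim Z$ and $G=G_x$. For all $M$ and $\lambda$,*
$$q^eN_Z(M-G,\lambda)\le N_Z(qM,q\lambda)\le q^eN_Z(M+G,\lambda-A).$$

*Proof.* We may assume $Z\not\subset\operatorname{Supp}M$. Also $Z\not\subset\operatorname{Supp}G$. Exactly $q^e$ of the monomials $x^a$ have nonzero restriction to $Z$, and these restrictions are independent over $\kappa(Z)^q$.

If $g\in\mathcal F^\lambda H^0(M-G)$, then $g^qx^a\in\mathcal F^{q\lambda}H^0(qM)$. If $f\in\mathcal F^{q\lambda}H^0(qM)$, then $f_a\in\mathcal F^{\lambda-A}H^0(M+G)$ by (3.1) and Lemma 3.1(2). Restricting to $Z$ gives the two inequalities. ∎

The next estimate detects the second-order term.

**Proposition 3.3.** *Let $x,y$ be coordinate systems such that $G=G_x$ and $G'=G_y$ have no common component and $v(G)=v(G')=0$. Let $\mathcal D$ be the finite set of integral divisors $D$ with $-G\le D\le G+2G'$. There are $D_j,D_j'\in\mathcal D$, $1\le j\le r$, with*
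$$\frac1r\sum D_j=\theta\operatorname{div}dx,\qquad\frac1r\sum D_j'=G+G'-\theta\operatorname{div}dy,\tag{3.2}$$
*such that, for every divisor $M$ and every coordinate system $z$,*
$$h(M+G)+h(M+G')-\frac1r\sum h(M+D'_j)\le\frac{h(qM)}{q^n}\le\frac1r\sum h(M+D_j),\tag{3.3}$$
$$\frac{W(qM)}{q^{n+1}}\le\frac1r\sum W(M+D_j)+\theta A\,h(M-G)+A\big(h(M+G)-h(M-G)\big),\tag{3.4}$$
$$\frac{W(qM)}{q^{n+1}}\ge W(M+G)+W(M+G')-\frac1r\sum W(M+D'_j)+\theta A_z(v)\,h(M-\Pi_z).\tag{3.5}$$

*Proof.* **Step 1: the divisors.** Order the monomials $x^a$. Given a lattice and a prime divisor $P$, consider the elements of its stalk at $P$ that lie in the span of the first $j$ monomials. Their $j$-th coefficients form a fractional ideal. As $P$ varies, these ideals define a line bundle $\mathcal O(D)\subset\mathbb K$.

Let $D_j$ be the divisors so obtained from $\mathcal E$. Let $D'_j$ be those obtained from the reflexive hull $\Lambda$ of $\Lambda_x(G)+\Lambda_y(G')$. By (3.1), $\Lambda_x(G)\subset\Lambda\subset\Lambda_x(G+2G')$, and all the $D_j,D'_j$ lie in $\mathcal D$.

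Again by (3.1), $\Lambda_x(G)=\mathcal E$ off $G$, and $\Lambda_y(G')=\mathcal E$ off $G'$. Since $G$ and $G'$ have no common component,
$$\mathcal E=\Lambda_x(G)\cap\Lambda_y(G').\tag{3.6}$$
Moreover $\Lambda_P=\Lambda_y(G')_P$ if $P\subset G'$, and $\Lambda_P=\Lambda_x(G)_P$ otherwise.

A lattice over a discrete valuation ring has a triangular basis. So the coefficient of $P$ in $\sum D_j$ is minus the order at $P$ of the determinant of a basis of $\mathcal E_P$. Take the basis $(u^a)$, with $u$ étale at $P$. By Lemma 3.1(3), the coefficient is $r\theta\operatorname{ord}_P(dx)$.

In the same way, the coefficient of $P$ in $\sum D'_j$ is $r\operatorname{ord}_PG'-r\theta\operatorname{ord}_P(dy)$ if $P\subset G'$, and $r\operatorname{ord}_PG$ otherwise. This proves (3.2).

**Step 2: the model norm.** Replacing $M$ by a linearly equivalent divisor, assume $v(M)=0$. Put $\mathcal V=H^0(qM)$ and $\nu_0(f)=\min_av(f_a)$. Both $(x^a)$ and $(y^a)$ are bases of the stalk of $\mathcal E$ at the centre of $v$. Hence $\nu_0$ is given by the same formula in the basis $(y^a)$.

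Filter $\mathcal V$ by the spans of the first $j$ monomials. The $j$-th coefficient embeds the $j$-th quotient in $H^0(M+D_j)$ without decreasing norms, and all these norms are nonnegative. Therefore
$$\operatorname{wt}(\mathcal V,\nu_0)\le\sum W(M+D_j).\tag{3.7}$$
Likewise $\operatorname{wt}(H^0(M\otimes\Lambda),\nu_0)\le\sum W(M+D'_j)$. By (3.6) and (2.2),
$$\operatorname{wt}(\mathcal V,\nu_0)\ge rW(M+G)+rW(M+G')-\sum W(M+D'_j).\tag{3.8}$$
The same argument with dimensions in place of weights gives (3.3).

**Step 3: the true norm.** Put $\nu(f)=v(f)/q$, so that $\operatorname{wt}(\mathcal V,\nu)=W(qM)/q$. Since $v(x_i)\ge0$ and $v(G)=0$, Lemma 3.1(2) gives $0\le\nu-\nu_0\le A$. These inequalities pass to quotients.

For a subspace $U\subset\mathcal V$ put $\operatorname{def}(U)=\operatorname{wt}(U,\nu)-\operatorname{wt}(U,\nu_0)$. By additivity of weights,
$$\operatorname{def}(U)\le\operatorname{def}(\mathcal V)\le\operatorname{def}(U)+A\dim(\mathcal V/U).\tag{3.9}$$

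First take $U=\bigoplus_aB\cdot x^a$ with $B=H^0(M-G)$. Then $\operatorname{wt}(U,\nu_0)=r\operatorname{wt}(B,v)$. Let $t$ be adapted to $F$. By Lemma 3.1, the basis $(t^a)$ diagonalizes $\nu$, and
$$\sum_a\nu(t^a)=r\theta,\qquad v(\det(x/t))=r\theta\,v(dx/dt)=r\theta(A-1).$$
So Lemma 2.1 gives $\operatorname{def}(U)\le r\theta A\,h(M-G)$. Also $\dim\mathcal V\le r\,h(M+G)$ by (3.1). Now (3.7) and (3.9) give (3.4).

Next take $U=\bigoplus_aB\cdot z^a$ with $B=H^0(M-\Pi_z)$. It lies in $\mathcal V$ by (3.1). Apply the lower bound of Lemma 2.1 to $\nu$ and the upper bound to $\nu_0$:
$$\operatorname{def}(U)\ge\dim B\Big(\sum_a\nu(z^a)-v(\det(z/x))\Big)=r\theta\dim B\,\big(v(z_1\cdots z_n)-v(dz/dx)\big).$$
The last bracket is $A_z(v)$, because $v(\operatorname{div}dx)=0$. Now (3.8) and (3.9) give (3.5). ∎

## 4. Uniform first-order estimates over $\mathbb C$

Return to the complex variety $Y$, and fix a very ample divisor $H$.

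**Convention.** Constants, implied constants, and the thresholds in "$k$ large" are independent of $v$.

Write $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$. Since $\Delta_Y$ has simple normal crossing support and coefficients less than $1$,
$$C^{-1}A\le A_{X,\Delta}(v)\le CA.$$
The multiplicity bound for log canonical thresholds gives $v(D)\le(D\cdot H^{n-1})A$ for every effective $\mathbb Q$-divisor $D$. In particular, $T(v):=\sup\{v(D):0\le D\sim_{\mathbb Q}L\}$ is at most $CA$.

Write $L\sim_{\mathbb Q}(\text{ample})+E_0$ with $E_0\ge0$. Call $Z$ *admissible* if $Z=Y$, or if $Z$ is a prime divisor not contained in $\operatorname{Supp}E_0$. For admissible $Z$ and any divisor $D$, the divisor $mL+D$ has a section that is nonzero on $Z$, for all large $m$.

### Reduction modulo $p$

Fix $v=\operatorname{ord}_F$, with $F$ on a smooth projective model $\mu:Y'\to Y$. Fix finitely many divisors and coordinate systems on $Y$, including $L$ and the admissible $Z$ under consideration.

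Spread these data out over a finitely generated subring $R\subset\mathbb C$. After localizing $R$, the following hold on every geometric fibre:

- the varieties are smooth, projective and integral, and $\mu$ is birational;
- the finitely many prime divisors involved stay prime and distinct;
- the formulas for their pullbacks, for $K_{Y'/Y}$, and for the divisors of the functions $x_j$ and the forms $dx$ persist.

In particular $A$, $G_x$, $\Pi_x$ and $A_x(v)$ are unchanged.

For each integral combination $M$ of the chosen prime divisors on $Y$, and each integer $\lambda\ge0$, the number $h^0(\mu^*M-\lambda F)$ takes its complex value over a dense open subset of $\operatorname{Spec}R$. Enumerate these countably many conditions, and choose a closed point satisfying the first $i$ of them. A superscript $(i)$ refers to the geometric fibre over this point, which has positive characteristic. By (2.1) and monotonicity in $\lambda$,
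$$\text{for each fixed }M,\quad N_Z^{(i)}(M,\cdot)=N_Z(M,\cdot)\quad\text{for all }i\gg0.\tag{4.1}$$

We use the following theorem, valid in every characteristic [KK, Cu]. *If $U_\bullet$ is a graded linear series on a projective variety of dimension $e$, and $U_m\ne0$ for all large $m$, then $\lim\dim U_m/m^e$ exists.*

Let $Z$ be admissible of dimension $e$, and put
$$g_i(t)=\limsup_m\frac{N^{(i)}_Z(mL,mt)}{m^e},\qquad T_i=\sup\{\lambda/m:N_Z^{(i)}(mL,\lambda)>0\}.$$
Intersecting with an ample class on $Y'$ shows that $T_i$ is finite. Apply (4.1) to two consecutive large multiples of $L$. After discarding finitely many $i$, we get $h_Z^{(i)}(mL)>0$ for all large $m$.

If $t<T_i$, there is a section of some $m_1L$, nonzero on $Z$, of order greater than $m_1t$. Multiplying its powers by sections of bounded degree shows that $N^{(i)}_Z(mL,mt)>0$ for all large $m$. If $t>T_i$, these numbers vanish. So $g_i(t)$ is a true limit for every $t\ne T_i$. By dominated convergence, the limits
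$$V^{(i)}=\lim_m\frac{h^{(i)}(mL)}{m^n},\qquad I^{(i)}=\lim_m\frac{W^{(i)}(mL)}{m^{n+1}}\tag{4.2}$$
exist.

**Proposition 4.1.** *Let $Z$ be admissible of dimension $e$. For each $v$ there is a non-increasing function $f_Z:\mathbb R\to[0,\infty)$, constant on $(-\infty,0]$, with the following property. For each divisor $D$ there is an integer $c>0$, independent of $v$, such that for all $k>c$ and $\lambda\in\mathbb R$,*
$$(k-c)^ef_Z\Big(\frac{\lambda+2A}{k-c}\Big)\le N_Z(kL+D,\lambda)\le(k+c)^ef_Z\Big(\frac{\lambda-2A}{k+c}\Big).\tag{4.3}$$

*Proof.* Fix $x$ as in Proposition 3.2, independently of $v$, and put $G=G_x$. Apply that proposition on the $i$-th fibre with $M=kL$ and $\lambda=kt$, and let $q\to\infty$. For $t\ne T_i$ we get
$$N^{(i)}_Z(kL-G,kt)\le k^eg_i(t)\le N^{(i)}_Z(kL+G,kt-A).$$
Put $f_Z=\limsup_ig_i$. By (4.1), the same inequalities hold over $\mathbb C$, with $f_Z$ in place of $g_i$, for $t$ outside a countable set. By monotonicity, for all $t$,
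$$N_Z(kL-G,kt+2A)\le k^ef_Z(t)\le N_Z(kL+G,kt-2A).$$

Choose $c$ so that both divisors $cL-G\pm D$ have sections that are nonzero on $Z$. Multiplication by these sections gives
$$N_Z((k-c)L+G,\lambda)\le N_Z(kL+D,\lambda)\le N_Z((k+c)L-G,\lambda),$$
and (4.3) follows. ∎

By (4.3), every limit point of $N_Z(kL,kt)/k^e$ lies between $f_Z(t+)$ and $f_Z(t-)$. In particular, $f_Z$ vanishes on $(T(v),\infty)$, and $f_Y(t)=\operatorname{vol}(L-tF)/n!$ for almost all $t>0$.

Put $V_Z=f_Z(0)$ and $I_Z=\int_0^\infty f_Z$. Letting $\lambda\to-\infty$ in (4.3) gives
$$(k-c)^eV_Z\le h_Z(kL+D)\le(k+c)^eV_Z.\tag{4.4}$$
So $V_Z$ is independent of $v$, and $I_Z\le V_ZT(v)\le CA$. Integrating (4.3) over $\lambda\ge0$ gives
$$W_Z(kL+D)=I_Zk^{e+1}+O_{Z,D}(Ak^e).\tag{4.5}$$
For $Z=Y$ we write $V=V_Y=\operatorname{vol}(L)/n!$ and $I=I_Y=VS(v)$.

**Proof of Theorem C(1).** Put $\tau=m/d_k$. Then
$$k\tau S_{k,m}(v)=\int_0^\infty\min\{\tau,N(kL,\lambda)/d_k\}\,d\lambda .$$
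By (4.4), the numbers $\rho_\pm=(k\pm c)^nV/d_k$ satisfy $\rho_-\le1\le\rho_+$ and $\rho_\pm=1+O(1/k)$. So (4.3) gives
$$\rho_-\big((k-c)\mathcal S_\tau(v)-2A\big)\le kS_{k,m}(v)\le\rho_+\big((k+c)\mathcal S_\tau(v)+2A\big).$$
Since $\mathcal S_\tau\le T\le CA$, the first estimate follows. Taking suprema gives $|\delta_{k,m}^{-1}-\boldsymbol\delta_\tau^{-1}|\le C/k$. The second estimate follows because $\boldsymbol\delta_\tau\le\delta$. ∎

**Lemma 4.2.** *There are homomorphisms $V',I':\operatorname{Pic}Y\to\mathbb R$, with $V'$ independent of $v$ and $I'(D)=O_D(A)$, such that*
$$h(kL+D)=h(kL)+V'(D)k^{n-1}+O_D(k^{n-2}),$$
$$W(kL+D)=W(kL)+I'(D)k^n+O_D(Ak^{n-1}).$$

*Proof.* Write $D\sim\sum n_jZ_j$ with $Z_j$ admissible prime divisors. By (2.1),
$$h(M)-h(M-Z)=h_Z(M),\qquad W(M)-W(M-Z)=v(Z)h(M-Z)+W_Z(M).$$
Add or subtract the $Z_j$ one at a time, and use (4.4) and (4.5). This gives the expansions, with
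$$V'(D)=\sum n_jV_{Z_j},\qquad I'(D)=\sum n_j\big(v(Z_j)V+I_{Z_j}\big).\tag{4.6}$$
The expansions themselves show that these numbers depend only on the class of $D$. ∎

**Lemma 4.3.** *For each divisor $D$,*
$$\nabla_DS(v)=\frac{I'(D)-S(v)V'(D)}V=O_D(A),\qquad V'(D)=\frac{\langle L^{n-1}\rangle\cdot D}{(n-1)!}.$$
*Moreover, $S(L+tD;v)=S(v)+t\nabla_DS(v)+O_D(t^2A)$ for small $t$.*

*Proof.* We use [BFJ, Theorems A and B]. On a smooth projective variety, the volume is $C^1$ on the big cone, with differential $n\langle\xi^{n-1}\rangle$ at $\xi$. At a big $\mathbb Q$-divisor, its derivative along a prime divisor is $n$ times the restricted volume.

The volume is also locally Lipschitz on the Néron–Severi space. For big $\xi$, the class $\xi-sF$ lies on the boundary of the big cone for only one $s\ge0$. Hence $\xi\mapsto\frac1{n!}\int_0^\infty\operatorname{vol}(\xi-sF)\,ds$ is $C^1$ and can be differentiated under the integral sign.

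We claim that its differential at $L$ is $I'$. It suffices to check this on admissible prime divisors $Z$ with $v(Z)=0$ and $\mu^*Z$ prime, since these generate $\operatorname{Pic}Y$. For rational $s\in(0,T(v))$, (4.3) gives
$$f_Z(s+)\le\frac{\operatorname{vol}_{Y'|\mu^*Z}(L-sF)}{(n-1)!}\le f_Z(s-).$$
The middle term is the derivative of $\operatorname{vol}/n!$ along $\mu^*Z$, which is continuous in $s$. So this derivative equals $f_Z$ almost everywhere, and its integral is $I_Z=I'(Z)$. This proves the claim.

Similarly, (4.4) shows that $V'$ is the differential of $\operatorname{vol}/n!$ at $L$. The two formulas follow.

For the last assertion, let $L_t=L+tD$ with $t$ small and rational. The $Z_j$ in (4.6) remain admissible for $L_t$. Define $V_Z$ and $I_Z$ for $L_t$ by homogeneity, using (4.4) and (4.5). Choose $c$ so that $cL\pm D$ have sections that are nonzero on each $Z_j$. Multiplying by powers of these sections gives, for $Z=Y$ or $Z=Z_j$,
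$$(1-c|t|)^{e+1}I_Z(L)\le I_Z(L_t)\le(1+c|t|)^{e+1}I_Z(L).$$
The same holds for $V_Z$, with exponent $e$. Applying the first formula and (4.6) to $L_t$, we obtain
$$\nabla_DS(L_t;v)=\nabla_DS(L;v)+O_D(|t|A).$$
By continuity this holds for real $t$. Now integrate in $t$. ∎

In particular, $|\beta(v)|\le CA$.

## 5. The second-order estimate

Say that a coordinate system $z$ has *degree at most $b$* if each $z_j$ is a quotient of two sections of $bH$.

**Proposition 5.1.** *We have*
$$h(kL)=Vk^n-\tfrac12V'(K_Y)k^{n-1}+O(k^{n-2}).\tag{5.1}$$
*For all $v$ and all large $k$,*
$$S_k(v)\ge S(v)-\frac{\beta(v)}{2k}-\frac{CA}{k^2}.\tag{5.2}$$
*Suppose that $0\le\varepsilon\le1$, and that $A_z(v)\ge(1-\varepsilon)A$ for some $z$ of degree at most $b$. Then, for $k\ge k_b$,*
$$S_k(v)\le S(v)-\frac{\beta(v)}{2k}+\frac{\varepsilon A}{2k}+\frac{C_bA}{k^2}.\tag{5.3}$$
*The constants $C_b$ and $k_b$ are independent of $v$, $z$ and $\varepsilon$.*

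*Proof.* A general linear projection is étale at any prescribed finite set of points. Given a closed point of $Y$, choose $x$ étale there. Then choose $y$ étale at that point and at one point of each component of $G_x$. The divisors $G_x$ and $G_y$ have no common component, and both avoid the given point.

By quasi-compactness there is a **finite** list of such pairs $(x,y)$ for which the open sets $Y\setminus\operatorname{Supp}(G_x+G_y)$ cover $Y$. Given $v$, choose a pair from the list whose open set contains the centre of $v$. Over all $v$, only finitely many divisors occur in the corresponding sets $\mathcal D$. So Lemma 4.2 applies to all of them with one constant.

Reduce modulo $p$ as in §4, including $x$, $y$ and $z$ among the data. Fix a large $k$. By (4.1), for $i\gg0$ the values of $h^{(i)}$ and $W^{(i)}$ at the finitely many divisors $kL+D$ with $D\in\mathcal D$, and at $kL-\Pi_z$, equal their complex values.

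Apply Proposition 3.3 on the $i$-th fibre with $M=kL$, and expand these complex values by Lemma 4.2. The identities (3.2) involve only the coefficients of the components of $G+G'$, so they also hold over $\mathbb C$. Since $\operatorname{div}dx\sim\operatorname{div}dy\sim K_Y$, both
$$\frac1r\sum W(kL+D_j)\qquad\text{and}\qquad W(kL+G)+W(kL+G')-\frac1r\sum W(kL+D_j')$$
equal $W(kL)+\theta I'(K_Y)k^n+O(Ak^{n-1})$. The implied constant is independent of $q$ and $i$.

By (4.4), $h(kL\pm G)=Vk^n+O(k^{n-1})$. Since $z$ has degree at most $b$,
$$h(kL-\Pi_z)\ge h(kL-nbH)\ge Vk^n-C_bk^{n-1}.$$
Now let $q\to\infty$ in (3.4) and (3.5), so that $\theta\to\frac12$. By (4.2), for all $i\gg0$,
$$I^{(i)}k^{n+1}\le W(kL)+\tfrac12\big(I'(K_Y)+AV\big)k^n+CAk^{n-1},\tag{5.4}$$
$$I^{(i)}k^{n+1}\ge W(kL)+\tfrac12\big(I'(K_Y)+(1-\varepsilon)AV\big)k^n-C_bAk^{n-1}.\tag{5.5}$$
Only (5.5) uses $z$.

The sequence $I^{(i)}\ge0$ does not depend on $k$, and it is bounded by (5.4). Let $I^\infty$ be a limit point. Then (5.4) and (5.5) hold with $I^\infty$ in place of $I^{(i)}$, for **all** large $k$.

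Every $v$ admits some $z$ as in the statement, for example one adapted to $F$. So we may divide both inequalities by $k^{n+1}$ and let $k\to\infty$. By (4.5), $I^\infty=I$. Hence (5.4) and (5.5) hold with $I$ in place of $I^{(i)}$.

The same argument, applied to (3.3) and $V^{(i)}$, gives (5.1).

Finally, divide the resulting bounds on $W(kL)$ by $k\,h(kL)$. By Lemma 4.3,
$$\beta(v)=A+\frac{I'(K_Y)-S(v)V'(K_Y)}V .$$
Since $I$ and $I'(K_Y)$ are $O(A)$, we obtain (5.2) and (5.3). ∎

**Proof of Theorem C(2) and C(3).** For (2), use (5.2), together with (5.3) for $z$ adapted to $F$ and $\varepsilon=0$. Part (3) is (5.1) combined with Lemma 4.3. ∎

## 6. Proofs of Theorems A and B

The degree of a coordinate system adapted to $F$ is not bounded as $F$ varies. We show that valuations computing $\delta_k$ nevertheless satisfy the hypothesis of (5.3), with $b$ depending only on $\varepsilon$.

**Lemma 6.1.** *For each $b_0$ there is $b$ with the following property. Let $\mathfrak b\ne0$ be an ideal sheaf on $Y$ with $\mathfrak b\otimes\mathcal O(b_0H)$ globally generated, and let $v=\operatorname{ord}_F$. Then there are a coordinate system $z$ of degree at most $b$, and a valuation $v'$ that is trivial or a multiple of a divisorial valuation, such that*
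$$v'(\mathfrak b)=v(\mathfrak b),\qquad v'(P)=v(P)\ \text{ for each component }P\text{ of }\Delta_Y,\qquad A_Y(v')\le A_z(v).$$

*Proof.* Take a log resolution $\tilde Y\to Y$ of $\mathfrak b$ and $\Delta_Y$. Let $\Sigma$ be a simple normal crossing divisor on $\tilde Y$ containing the exceptional locus and the preimages of $V(\mathfrak b)$ and $\operatorname{Supp}\Delta_Y$. Cover $\tilde Y$ by finitely many charts with étale coordinates, such that each component of $\Sigma$ meeting a chart is cut out there by one of the coordinates.

These choices can be made so that all the coordinate systems have degree at most some $b=b(b_0)$. Indeed, the ideals are parametrized by the Grassmannians of $H^0(b_0H)$. Let $Q$ be an irreducible closed subset of one of these Grassmannians. Make the choices over the geometric generic point of $Q$, and write the finitely many coordinates as quotients of sections of some $bH$. These data spread out over a variety that is generically finite over $Q$. So one value of $b$ works on a dense open subset of $Q$. Noetherian induction proves the assertion.

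Now let $z$ be the coordinates of a chart containing the centre of $v$ on $\tilde Y$. Order them so that $z_1,\dots,z_s$ define the components of $\Sigma$ containing that centre. Let $v'$ be the monomial valuation with weights $v(z_1),\dots,v(z_s)$ along the corresponding stratum. It is trivial if $s=0$.

The valuations $v$ and $v'$ agree on divisors supported on $\Sigma$, which gives the first two properties. Since $dz$ generates the canonical sheaf of the chart, $v(\operatorname{div}_Ydz)=-v(K_{\tilde Y/Y})$. Therefore
$$A_z(v)\ge\sum_{j\le s}v(z_j)+v(K_{\tilde Y/Y})=A_Y(v').\qquad∎$$

Log canonical thresholds take finitely many values on a fixed linear system. So there are a $k$-basis type divisor $D_k$ with $\operatorname{lct}(X,\Delta;D_k)=\delta_k$, and a valuation $v_k=\operatorname{ord}_{F_k}$ computing this threshold. Necessarily
$$v_k(D_k)=S_k(v_k)=A_{X,\Delta}(v_k)/\delta_k.$$

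**Lemma 6.2.** *For each integer $m\ge1$ there is $b$ such that, for every large $k$, some $z$ of degree at most $b$ satisfies $A_z(v_k)\ge(1-\frac1m)A_Y(v_k)$.*

*Proof.* Write $\Delta_Y=\Delta_Y^+-\Delta_Y^-$ in positive and negative parts, and put $\Gamma=\Delta_Y^++\delta_k\pi^*D_k$. Since $(X,\Delta+\delta_kD_k)$ is log canonical,
$$A_Y(w)\ge w(\Gamma)-w(\Delta_Y^-)$$
for all divisorial $w$, with equality for $w=v_k$.

Let $\mathfrak b=\mathcal J(Y,m\Gamma)$ be the multiplier ideal. The numbers $\delta_k$ are bounded, so $b_1H-\Gamma$ is ample for some integer $b_1$ independent of $k$. By Nadel vanishing and Castelnuovo–Mumford regularity, $\mathfrak b\otimes\mathcal O(K_Y+(mb_1+n)H)$ is globally generated [La, Proposition 9.4.26]. So Lemma 6.1 applies, with $b_0$ depending only on $m$.

For every divisorial $w$,
$$m\,w(\Gamma)-A_Y(w)\le w(\mathfrak b)\le m\,w(\Gamma).$$
The first inequality follows from the definition of the multiplier ideal. For the second, choose $l$ with $lm\Gamma$ integral. Subadditivity [La, Theorem 9.5.20] gives $\mathcal O(-lm\Gamma)=\mathcal J(lm\Gamma)\subset\mathfrak b^l$.

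Take $z$ and $v'$ from Lemma 6.1 for $v=v_k$. Then
$$\begin{aligned}A_z(v)&\ge A_Y(v')\ge v'(\Gamma)-v'(\Delta_Y^-)\ge\tfrac1mv'(\mathfrak b)-v'(\Delta_Y^-)\\&=\tfrac1mv(\mathfrak b)-v(\Delta_Y^-)\ge v(\Gamma)-v(\Delta_Y^-)-\tfrac1mA_Y(v)=\big(1-\tfrac1m\big)A_Y(v).\qquad∎\end{aligned}$$

**Proof of Theorem A.** Put
$$\Psi(t)=\sup_v\frac{S(v)-t\beta(v)}{A_{X,\Delta}(v)} .$$
Apply (5.2) to all $v$. Apply (5.3) to $v_k$, using Lemma 6.2. For each $m$ and all $k$ large in terms of $m$, we get
$$\Psi\Big(\frac1{2k}\Big)-\frac C{k^2}\le\frac1{\delta_k}\le\Psi\Big(\frac1{2k}\Big)+\frac C{mk}+\frac{C_m}{k^2},\tag{6.1}$$
where $C$ is independent of $m$. Hence
$$\frac1{\delta_k}=\Psi\Big(\frac1{2k}\Big)+o\Big(\frac1k\Big).\tag{6.2}$$

The ratio $\beta/A_{X,\Delta}$ is bounded, so $\beta_*$ is finite. Let $\beta_\varepsilon$ be the infimum appearing in the definition of $\beta_*$. For $t>0$ we have $\Psi(t)\ge1/\delta-\varepsilon-t\beta_\varepsilon$. Letting $\varepsilon\to0$ gives
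$$\Psi(t)\ge1/\delta-t\beta_*.\tag{6.3}$$

Conversely, fix $\varepsilon>0$. For small $t>0$, valuations with $S/A_{X,\Delta}<1/\delta-\varepsilon$ do not affect the supremum. So $\Psi(t)\le1/\delta-t\beta_\varepsilon$.

Thus $\Psi(t)=1/\delta-t\beta_*+o(t)$ as $t\downarrow0$. Inserting this in (6.2) and inverting gives the expansion. The one-sided bound with error $O(k^{-2})$ follows from (6.3) and the left inequality in (6.1). ∎

**Proof of Theorem B.** Let $P$ be a $\pi$-exceptional prime divisor. Then $H^0(kL+P)=H^0(kL)$, so $W(kL+P)=W(kL)+v(P)h(kL)$. By Lemmas 4.2 and 4.3, $\nabla_PS(v)=v(P)$. Since $A_X(v)=A_Y(v)+v(K_{Y/X})$, it follows that
$$\beta=A_X+\nabla_{K_X}S.$$
The last assertion of Lemma 4.3 now gives
$$\Psi(t)=\frac1{\delta(L-tK_X)}-t+O(t^2).$$
Put $t=1/(2k)$ and multiply (6.2) by $k$. This proves the formula in (1).

Now suppose that $L$ and $-K_X-\frac n{n+1}\delta L$ are ample. We use the following consequence of Birkar's boundedness of complements [BLX, Theorem 3.5]. *For a klt Fano variety $X$ there is $N$ such that every divisor that is an lc place of a $\mathbb Q$-complement is an lc place of an $N$-complement.* Here a $\mathbb Q$-complement is a divisor $\Theta\ge0$ with $(X,\Theta)$ log canonical and $K_X+\Theta\sim_{\mathbb Q}0$. It is an $N$-complement if $N(K_X+\Theta)\sim0$. We may assume that $NK_X$ is Cartier.

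To produce a $\mathbb Q$-complement we use the compatible basis argument of [AZ] and [LXZ]. Fix $a$ with $aL$ very ample, and choose $B\in|aL|$ not containing the centre of $v_k$. Any two filtrations of a finite-dimensional vector space have a common compatible basis. Choose a basis of $H^0(kL)$ compatible both with $v_k$ and with the subspaces $H^0(kL-jB)$. Its basis type divisor has the form $\sigma_kB+\Gamma_k$, where
$$\Gamma_k\ge0,\qquad v_k(\Gamma_k)=S_k(v_k),\qquad a\sigma_k=\frac a{kd_k}\sum_{j\ge1}h^0\big((k-ja)L\big)\longrightarrow\frac1{n+1}.$$

By the definition of $\delta_k$, the pair $(X,\delta_k\Gamma_k)$ is log canonical, and $v_k$ is an lc place of it. Since $\Gamma_k\sim_{\mathbb Q}(1-a\sigma_k)L$, the divisor $-K_X-\delta_k\Gamma_k$ is ample for large $k$. Adding a general effective $\mathbb Q$-divisor in this class shows that $v_k$ is an lc place of a $\mathbb Q$-complement. Hence it is an lc place of an $N$-complement $\Theta_k$.

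The divisors $N\pi^*\Theta_k$ lie in one linear system. So Lemma 6.1 applies to $\mathfrak b=\mathcal O(-N\pi^*\Theta_k)$ with $b$ independent of $k$. It gives
$$A_z(v_k)\ge A_Y(v')\ge v'(\Delta_Y+\pi^*\Theta_k)=v_k(\Delta_Y+\pi^*\Theta_k)=A_Y(v_k).$$
Thus (5.3) applies to $v_k$ with $\varepsilon=0$ and fixed $b$. The error in (6.2) is then $O(k^{-2})$, which completes (1).

For (2), apply (1) to $L=-\rho K_X$, where $\rho$ is the Cartier index. In the anticanonical normalization it says that, for $\rho\mid k$,
$$\frac k{\delta_k}=\frac{k+\frac12}{\delta}-\frac12+o(1),$$
with error $O(1/k)$ when $\delta<\frac{n+1}n$. Inverting proves (2). ∎

## 7. There is no third coefficient in general

**Proposition 7.1.** *There is an ample line bundle on a smooth curve for which no expansion $\delta_k=a_0+a_1/k+a_2/k^2+o(k^{-2})$ exists.*

*Proof.* Let $X$ have genus two. Let $P_0$ be a Weierstrass point and $\eta$ a line bundle of order $3$. Put $L=\mathcal O(P_0)\otimes\eta$. For $k\ge4$ we have $d_k=k-1$.

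By Riemann–Roch, the vanishing orders of $H^0(kL)$ at a point $P$ are $0,\dots,k-4$, together with two elements of $\{k-3,\dots,k\}$. The pair $\{k-1,k\}$ cannot occur, since a line bundle of degree one has at most one independent section.

So the sum of the orders is $\binom{k-1}2+w_k(P)$, with $0\le w_k(P)\le3$. We have $w_k(P)=3$ exactly when the pair is $\{k-2,k\}$. This means that $kL\sim kP$ and that $P$ is a Weierstrass point.

For a Weierstrass point $P$, the class $P-P_0$ is $2$-torsion. Hence $w_k:=\max_Pw_k(P)$ equals $3$ if $3\mid k$, and is at most $2$ otherwise. Finally,
$$\frac1{\delta_k}=\frac12-\frac1k+\frac{w_k}{k(k-1)},$$
and $w_k$ does not converge. ∎
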